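\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ulam}{\underline{\lambda}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\DPP}{DPP}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}
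\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\noisy}{noisy\_copy}
\DeclareMathOperator{\sized}{sized\_noisy\_copy}
\DeclareMathOperator{\denoise}{denoise}

\title{Volume Sampling with Polylogarithmically Many Linear Solves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Volume sampling picks a set of $\tau$ indices with probability proportional to the corresponding principal minor of a positive semidefinite matrix $B$. Existing general samplers either factor a matrix of order at least $\tau$ or solve at least about $\tau$ linear systems. We prove that, for every $\tau$, polylogarithmically many approximate solves with diagonal shifts of $B$ suffice to sample with inverse polynomial error in total variation. The proof rests on an exact identity: a sample from any finite determinantal distribution with a real kernel is the pattern of slopes at the solution of a piecewise linear equation with a uniformly random right-hand side. It follows that volume sampling takes nearly linear time for well-conditioned sparse matrices, for diagonally dominant matrices, and for dense matrices with moderate polynomial spectral decay. It also follows that a random spanning tree can be generated with $O(\ln^2 n)$ Laplacian solves, and hence with nearly linear work and polylogarithmic depth.
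\end{abstract}

\section{Introduction}

Volume sampling is a rule for choosing a set of indices that are both important and far from linearly dependent. Given an $n\times n$ positive semidefinite matrix $B$, it selects a $\tau$-element set $S$ with probability proportional to $\Det(B_{S\times S})$. It is used in low-rank approximation \cite{drvw}, in machine learning \cite{kt} and in optimization \cite{rk,mdk}, and it includes the random spanning tree of a graph as a special case.

Rodomanov and Kropotov \cite{rk} showed that coordinate descent with this rule can gain much more than a factor $\tau$ from updating $\tau$ coordinates at once. The obstacle is the cost of a sample. They gave a sampler for sparse matrices and $\tau=2$, and asked whether larger sets can be generated at a cost suitable for large problems, such as $n^2$ in place of $n^3$, in particular for structured matrices. For \emph{linear systems} we know how to exploit many kinds of structure, including sparsity, spectral decay and diagonal dominance. A fast solver, however, does not by itself give determinants or marginal probabilities to the precision that samplers need. So the basic question is whether volume sampling is harder than solving linear systems.

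We show that it is not, up to logarithmic factors. Let $K$ be the kernel of a determinantal distribution, let $\varphi$ be the triangle wave with period $2$ and slopes $\pm1$, and let $\theta$ be uniform on $[-1,1]^n$. We prove that the equation
\begin{equation}\label{eq:intro}
x+(2K-I)\varphi(x)=\theta
\end{equation}
almost surely has one solution, and that the set $\{i:\varphi'(x_i)=1\}$ is an \emph{exact} sample (Theorem~\ref{thm:rep}). If the second term in \eqref{eq:intro} is halved and $K$ is symmetric, the equation can be solved by a contraction, and it yields a sample corrupted by independent noise. A logarithmic number of rounds removes the noise. For error $\eps$ in total variation, this leads to the following bounds.
\begin{itemize}
\item If $B=AA^T$ and $\tau$ is the number of columns of $A$, then $O(\ln^2(n/\eps))$ approximate solves with matrices $A^TWA$ suffice, where $W$ is diagonal. If $B$ is arbitrary and the size of $S$ is left free, then the same number of solves with matrices $B+D$ suffices, where $D$ is diagonal (Theorem~\ref{thm:dpp}).
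\item For arbitrary $B$ and any prescribed $\tau$, polylogarithmically many solves with matrices $B+D$ suffice (Theorem~\ref{thm:vol}).
\end{itemize}
The algorithms compute no determinants and no marginal probabilities.

Up to logarithmic factors, and for every $\tau$, a sample therefore costs $\nnz(B)\sqrt\kappa$ operations if $B$ has condition number $\kappa$, and $\nnz(B)+n$ operations if $B$ is diagonally dominant. It costs $n^2$ operations if $B$ has $O(n)$ non-zero elements, or if $B$ is dense with eigenvalues of order $i^{-\beta}$, $0\le\beta<4$. We also obtain what is, to our knowledge, the first sampler of random spanning trees with both nearly linear work and polylogarithmic depth.

\subsection{Related work}

The classical exact samplers choose the elements one by one, using dense linear algebra \cite{hkpv,dr,kt}. Markov chain samplers exchange one element per step \cite{aor}. Their steps can be implemented by iterative methods \cite{lsj}, but about $\tau$ steps are needed just to replace the initial set. Intermediate sampling reduces the dependence on $n$ \cite{cdv}. The strongest general result that we know is due to Anari, Liu and Vuong \cite{alv}. It takes $\tO(n\tau^{\omega-1})$ operations for preprocessing and $\tO(\tau^\omega)$ per sample, where $\omega$ is the exponent of matrix multiplication. For $\tau$ proportional to $n$ this is $\tO(n^\omega)$, even when $B$ is sparse and well-conditioned. Derezi\'nski and Yang \cite{dy} avoid volume sampling inside linear solvers by randomly rotating the system, which does not produce samples for the original matrix.

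Much more is known for spanning trees. Schild \cite{schild} obtained almost linear time by combining Laplacian solvers with random walks on the graph. Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{alovv} obtained nearly linear time by a sequential exchange walk with dynamic trees. Both algorithms are specific to graphs. Samplers of polylogarithmic depth are known for trees \cite{ahss} and for determinantal distributions \cite{ahlvxy}, but they use dense matrix computations.

Our outer loop is a discrete form of Eldan's stochastic localization \cite{eldan}, viewed as repeated noisy observation of a hidden sample \cite{em}. It is not new, and \cite{ahlvxy} is the closest work in this respect. There the observations are simulated from computed marginal probabilities. Our contribution is a way to generate an observation without them.

The proof of our identity counts solutions by a Jacobian, as in the Kac--Rice formula \cite{aw}. The idea of producing a determinantal weight as a Jacobian is familiar from the Nicolai map \cite{nicolai}. Geometrically, the identity describes a periodic tiling by parallelepipeds. Related tilings appear in de Bruijn's multigrid construction \cite{debruijn} and in geometric proofs of matrix-tree theorems \cite{abks,bby,mcdonough}. Zonotope tilings have been used for sampling through linear programming \cite{bby,gbv}. We have not seen equation \eqref{eq:intro} or its damped version in this literature. Finally, imposing a size constraint by several mild rejection steps is in the spirit of probabilistic divide-and-conquer \cite{ad}.

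\subsection{Contents}

Section~\ref{sec:method} describes the sampler for determinantal distributions, and Section~\ref{sec:analysis} analyzes it. Section~\ref{sec:size} extends it to sets of any prescribed size. Section~\ref{sec:examples} derives running times for several classes of matrices. Two auxiliary lemmas are proved in the appendices.

\subsection{Notation}

We write $[n]:=\{1,\dots,n\}$, and $B_{S\times S}$ is the principal submatrix indexed by $S\subseteq[n]$. The empty determinant equals $1$. The symbol $\|\cdot\|$ denotes the Euclidean norm or the spectral norm, and $\|v\|_M:=\langle Mv,v\rangle^{1/2}$. The matrix $B$ is always real, symmetric and positive semidefinite, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$ and $\nnz(B)$ non-zero elements.

We identify $S\subseteq[n]$ with the vector $s\in\{-1,1\}^n$ such that $s_i=1$ iff $i\in S$. The triangle wave is $\varphi(t):=\min_{z\in2\Z}|t-z|$, and $\varphi'(t)\in\{-1,1\}$ is its right derivative. Scalar functions and products act on vectors coordinatewise. A random variable is \emph{$\eps$-close} to a distribution if its law is within $\eps$ of it in total variation.

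We count operations on real numbers, including elementary functions and the generation of uniform random variables. The notation $\tO$ hides powers of $\ln(n/\eps)$ and of the logarithms of the ratios ($\Lambda$, $\kappa$, $U$) named in the statement.

\section{Sampling by a fixed-point iteration}\label{sec:method}

We work with the following two distributions.

\begin{definition}[Volume sampling]
The distribution $\DPP(B)$ assigns to each $S\subseteq[n]$ the probability $\Det(B_{S\times S})/\Det(I+B)$. For $1\le\tau\le\Rank(B)$, the distribution $\Vol_\tau(B)$ is $\DPP(B)$ conditioned on $|S|=\tau$.
\end{definition}

A distribution on subsets of $[n]$ is \emph{determinantal with kernel} $K\in\R^{n\times n}$ if $\Pr(T\subseteq S)=\Det(K_{T\times T})$ for all $T\subseteq[n]$. Expanding in powers of $z_i-1$ shows that this is equivalent to
\begin{equation}\label{eq:gen}
\E\prod_{i\in S}z_i=\Det\bigl(I-K+K\Diag(z)\bigr),\qquad z\in\R^n.
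\end{equation}
Substitute $z_i=(1+u_i)/(1-u_i)$ and multiply by $\prod_i(1-u_i)$. By continuity, for all $u\in\R^n$ we get
\begin{equation}\label{eq:signs}
\E\prod_{i=1}^n(1+u_is_i)=\Det\bigl(I+R\Diag(u)\bigr),\qquad R:=2K-I.
\end{equation}

For any distribution $\pi$ on subsets of $[n]$ and any positive vector $w$, define the \emph{reweighted} distribution by $\pi_w(S)\propto\pi(S)\prod_{i\in S}w_i$, and put $W:=\Diag(w)$. Our only access to reweighted distributions is through approximate solutions of linear systems.

\begin{definition}[Solve]
Let $M$ be positive definite. A \emph{$\gamma$-solve} with $M$ takes a vector $b$ and returns any vector $z$ such that $\|z-M^{-1}b\|_M\le\gamma\|M^{-1}b\|_M$.
\end{definition}

\begin{lemma}\label{lem:kernel}
Let $w$ be a positive vector, and consider either of the following settings:
\begin{enumerate}
\item[(a)] $\mu=\DPP(B)$ and $M_w:=B+W^{-1}$;
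\item[(b)] $\mu=\Vol_d(AA^T)$ and $M_w:=A^TWA$, where $A\in\R^{n\times d}$ has rank $d$.
\end{enumerate}
Then $\mu_w$ is determinantal with a symmetric kernel $K_w$, and $R_w:=2K_w-I$ satisfies $\|R_w\|\le1$. For any $v\in\R^n$, one $\gamma$-solve with $M_w$ gives a vector $r$ with $\|r-R_wv\|\le2\gamma\|v\|$. The additional cost is $O(n)$ in case (a) and $O(n+\nnz(A))$ in case (b).
\end{lemma}

\begin{proof}
In case (a), $\mu_w=\DPP(L)$ for $L:=W^{1/2}BW^{1/2}$. Its generating function is $\Det(I+L\Diag(z))/\Det(I+L)$. Hence \eqref{eq:gen} holds with
\[
K_w=I-(I+L)^{-1}=I-GM_w^{-1}G^T,\qquad G:=W^{-1/2}.
\]
In case (b), put $G:=W^{1/2}A$. By the Cauchy--Binet formula, the generating function is
\[
\Det\bigl(M_w^{-1}G^T\Diag(z)G\bigr)=\Det\bigl(I+GM_w^{-1}G^T(\Diag(z)-I)\bigr),
\]
so $K_w=GM_w^{-1}G^T$.

In both cases $G^TG\preceq M_w$. Thus $0\preceq GM_w^{-1}G^T\preceq I$ and $\|R_w\|\le1$. Let $z$ be the result of a $\gamma$-solve for $b:=G^Tv$. Then
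\[
\|Gz-GM_w^{-1}b\|\le\|z-M_w^{-1}b\|_{M_w}\le\gamma\|b\|_{M_w^{-1}}\le\gamma\|v\|.
\]
Take $r:=v-2Gz$ in case (a) and $r:=2Gz-v$ in case (b).
\end{proof}

The basic step of the sampler produces a corrupted sample.

\begin{definition}[Noisy copy]
Let $s\sim\pi$ and $0\le\delta\le1$. A \emph{$\delta$-noisy copy} of $s$ is the vector $o\in\{-1,1\}^n$ obtained by flipping each $s_i$ independently with probability $(1-\delta)/2$. We denote its law by $N_\delta\pi$.
\end{definition}

Thus $\Pr(o\mid s)=2^{-n}\prod_i(1+\delta o_is_i)$. This has two consequences. First, if $\pi$ is determinantal, then \eqref{eq:signs} gives
\begin{equation}\label{eq:noisylaw}
N_\delta\pi(o)=2^{-n}\Det\bigl(I+\delta R\Diag(o)\bigr).
\end{equation}
Second, for any $\pi$ and $\delta<1$, Bayes' rule shows that
\begin{equation}\label{eq:bayes}
\text{the law of $s$ given $o$ is $\pi_{\rho^o}$,}\qquad\text{where }\rho:=\frac{1+\delta}{1-\delta}.
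\end{equation}

The determinant in \eqref{eq:noisylaw} is the Jacobian of the map $x\mapsto x+\delta R\varphi(x)$ at the points where $\varphi'(x)=o$. This suggests inverting the map at a uniformly random point, which is what Algorithm~\ref{alg:noisy} does. Algorithm~\ref{alg:denoise} repeatedly generates a noisy copy, updates the weights by \eqref{eq:bayes}, and finally takes a majority vote.

\begin{algorithm}[ht]
\caption{$\noisy(w,\delta,\eta)$}\label{alg:noisy}
\begin{algorithmic}
\REQUIRE one of the settings of Lemma~\ref{lem:kernel}; positive vector $w$; $0<\delta\le\frac12$; $0<\eta<1$.
\STATE Set $J:=\lceil\log_2(2n^{3/2}/\eta)\rceil$ and $\gamma:=\eta/(8n^{3/2})$.
\STATE Draw $\theta$ uniformly from $[-1,1]^n$ and set $x^{(0)}:=\theta$.
\FOR{$0\le j\le J-1$}
\STATE Using one $\gamma$-solve with $M_w$, find $r^{(j)}$ with $\|r^{(j)}-R_w\varphi(x^{(j)})\|\le2\gamma\sqrt n$.
\STATE Set $x^{(j+1)}:=\theta-\delta r^{(j)}$.
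\ENDFOR
\RETURN $\varphi'(x^{(J)})$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\denoise(\mathcal O,w,\delta,T)$}\label{alg:denoise}
\begin{algorithmic}
\REQUIRE randomized procedure $\mathcal O$ from positive vectors to $\{-1,1\}^n$; positive vector $w$; $0<\delta<1$; number of rounds $T$.
\STATE Set $y:=0\in\Z^n$ and $\rho:=(1+\delta)/(1-\delta)$.
\FOR{$1\le t\le T$}
\STATE Using fresh randomness, compute $o^{(t)}:=\mathcal O(w\rho^y)$ and set $y:=y+o^{(t)}$.
\ENDFOR
\RETURN $\{i:y_i>0\}$
\end{algorithmic}
\end{algorithm}

\section{Convergence analysis}\label{sec:analysis}

\subsection{Fixed-point representation}

The analysis is based on the following identity, which does not require symmetry.

\begin{theorem}[Fixed-point representation]\label{thm:rep}
Let $\pi$ be a determinantal distribution with kernel $K\in\R^{n\times n}$, let $R:=2K-I$, and let $0\le\delta\le1$. If $\theta$ is uniform on $[-1,1]^n$, then almost surely the equation
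\begin{equation}\label{eq:fixed}
x+\delta R\varphi(x)=\theta
\end{equation}
has exactly one solution $x^*\in\R^n$. Moreover, $\varphi'(x^*)\sim N_\delta\pi$, and $\varphi(x^*)$ is uniform on $[0,1]^n$ and independent of $\varphi'(x^*)$. In particular, $\varphi'(x^*)\sim\pi$ when $\delta=1$.
\end{theorem}

The proof is in Section~\ref{sec:proof}. The uniformity of $\varphi(x^*)$ keeps the solution away from the breakpoints of $\varphi$, so an approximate solution usually has the correct slopes.

\begin{lemma}\label{lem:noisy}
In either setting of Lemma~\ref{lem:kernel}, the output of $\noisy(w,\delta,\eta)$ is $\eta$-close to $N_\delta\mu_w$.
\end{lemma}

\begin{proof}
Let $x^*$ solve \eqref{eq:fixed} with $R=R_w$, and put $e_j:=\|x^{(j)}-x^*\|$. We have $\|\varphi(x)\|\le\sqrt n$ for all $x$, so Lemma~\ref{lem:kernel} provides the vectors $r^{(j)}$, and $e_0\le\sqrt n/2$. Since $\varphi$ is $1$-Lipschitz, $\|R_w\|\le1$ and $\delta\le\frac12$, we get $e_{j+1}\le e_j/2+\gamma\sqrt n$. Therefore
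\[
e_J\le2^{-J-1}\sqrt n+2\gamma\sqrt n\le\frac{\eta}{2n}.
\]
Hence the output equals $\varphi'(x^*)$ unless some $x_i^*$ is within $\eta/(2n)$ of an integer. For a fixed $i$ this has probability $\eta/n$, because $\varphi(x_i^*)$ is uniform on $[0,1]$. A union bound finishes the proof.
\end{proof}

\subsection{Removing the noise}

The next lemma is the standard localization argument. It holds for every distribution.

\begin{lemma}\label{lem:denoise}
Let $\pi$ be a distribution on subsets of $[n]$. Suppose that $\mathcal O(w')$ is $\eta$-close to $N_\delta\pi_{w'}$ for every argument $w'$ that can occur in Algorithm~\ref{alg:denoise}. Then the output of $\denoise(\mathcal O,w,\delta,T)$ is $(T\eta+ne^{-\delta^2T/2})$-close to $\pi_w$.
\end{lemma}

\begin{proof}
Replacing the $T$ calls by exact samples changes the law of the output by at most $T\eta$. So assume that they are exact.

Consider a second experiment, in which we draw one vector $s\sim\pi_w$ and then $T$ conditionally independent $\delta$-noisy copies of it. By \eqref{eq:bayes}, given the first $t$ copies with sum $y$, the law of $s$ is $\pi_{w\rho^y}$. Thus the next copy has law $N_\delta\pi_{w\rho^y}$. It follows that the copies have the same joint law as $o^{(1)},\dots,o^{(T)}$.

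In the second experiment, given $s$, the final value of $s_iy_i$ is a sum of $T$ independent signs with mean $\delta$. By Hoeffding's inequality, it is non-positive with probability at most $e^{-\delta^2T/2}$. So the majority vote equals $s$ with probability at least $1-ne^{-\delta^2T/2}$.
\end{proof}

\subsection{Determinantal distributions}

Combining the two lemmas gives our first reduction.

\begin{theorem}[Complexity for determinantal distributions]\label{thm:dpp}
Consider either setting of Lemma~\ref{lem:kernel}, and let $0<\eps\le\frac12$. Put $T:=\lceil8\ln(2n/\eps)\rceil$ and $\mathcal O(\cdot):=\noisy(\cdot,\frac12,\frac{\eps}{2T})$. Then the output of $\denoise(\mathcal O,w,\frac12,T)$ is $\eps$-close to $\mu_w$. The algorithm makes
\[
O\bigl(\ln^2(n/\eps)\bigr)
\]
solves of accuracy $(\eps/n)^{O(1)}$, with matrices $M_{w'}$ such that $3^{-T}\le w_i'/w_i\le3^T$. The additional cost per solve is $O(n)$ in case (a) and $O(n+\nnz(A))$ in case (b).
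\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:noisy} and~\ref{lem:denoise}, the error is at most $\eps/2+ne^{-T/8}\le\eps$. Each of the $T$ rounds makes $J=O(\ln(n/\eps))$ solves and multiplies each weight by $3$ or $\frac13$.
\end{proof}

Neither the number of solves nor their accuracy depends on the spectrum of $B$ or $A$. The errors of the solver may be biased and may depend on $\theta$.

\subsection{Proof of Theorem~\ref{thm:rep}}\label{sec:proof}

We show that \eqref{eq:fixed} always has a solution, and that the expected number of solutions is one. Put $\Phi(x):=x+\delta R\varphi(x)$. For $o\in\{-1,1\}^n$ define
\[
Q_o:=\{y\in\R^n:0\le o_iy_i\le1\text{ for all }i\},\qquad H_o:=I+\delta R\Diag(o).
\]
The sets $Q_o+2\Z^n$ cover $\R^n$, and a point with an integer coordinate lies in at least two of them. For $y\in Q_o$ and $z\in2\Z^n$ we have $\varphi(y+z)=\Diag(o)y$, and therefore
\begin{equation}\label{eq:affine}
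\Phi(y+z)=H_oy+z.
\end{equation}
By \eqref{eq:noisylaw}, $\Det(H_o)=2^nN_\delta\pi(o)\ge0$.

For a Borel set $E\subseteq Q_o$, let $m(E)$ be the number of solutions of \eqref{eq:fixed} in $E+2\Z^n$. We claim that
\begin{equation}\label{eq:count}
\E\,m(E)=N_\delta\pi(o)\Leb(E),
\end{equation}
where $\Leb$ is the Lebesgue measure. If $H_o$ is singular, then $H_oE+2\Z^n$ is a null set. In this case $m(E)=0$ almost surely, and both sides of \eqref{eq:count} vanish. Otherwise \eqref{eq:affine} gives $m(E)=\sum_{z\in2\Z^n}\one\{\theta-z\in H_oE\}$. The translates of $[-1,1]^n$ by $2\Z^n$ tile $\R^n$, so
\[
\E\,m(E)=2^{-n}\Leb(H_oE)=2^{-n}\Det(H_o)\Leb(E).
\]
This proves \eqref{eq:count}.

Let $m:=\sum_om(Q_o)$. Each $Q_o$ has unit volume, so $\E m=\sum_oN_\delta\pi(o)=1$. On the other hand, the map $x\mapsto\theta-\delta R\varphi(x)$ is continuous and has bounded range. By Brouwer's theorem it has a fixed point, so $m\ge1$ for every $\theta$. Hence $m=1$ almost surely. This means that the solution $x^*$ is unique and has no integer coordinate.

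Now \eqref{eq:count} says that $\Pr(x^*\in E+2\Z^n)=N_\delta\pi(o)\Leb(E)$. Taking $E=\Diag(o)E'$ for a Borel set $E'\subseteq[0,1]^n$, we obtain
\[
\Pr\bigl(\varphi'(x^*)=o,\ \varphi(x^*)\in E'\bigr)=N_\delta\pi(o)\Leb(E'),
\]
which is the remaining assertion. \qed

\section{Implementation of volume sampling of any size}\label{sec:size}

For $\tau<\Rank(B)$, the distribution $\nu:=\Vol_\tau(B)$ is in general not determinantal. One can sample from $\DPP(\alpha B)$ with a suitable scalar $\alpha$ until the size equals $\tau$, as in \cite{cdv}, but this may take about $\sqrt\tau$ trials. We apply rejection to the noisy copies instead. A very noisy copy says little about the size of the hidden set, so a constant fraction of the proposals can be accepted.

Throughout this section, $\mu:=\DPP(B)$, and we assume that a number
\[
\Lambda\ge\Tr(B)/\lambda_\tau
\]
is known. It is used only to bracket the scalar $\alpha$. Note that, for every $\alpha>0$, the distribution $\nu_w$ is $\mu_{\alpha w}$ conditioned on $|S|=\tau$.

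\subsection{The size of a determinantal sample}

For $S\sim\mu_w$ and $X:=|S|$, define
\[
p_w:=\Pr(X=\tau),\qquad F_w:=\Pr(X\ge\tau),\qquad\sigma_w:=\sqrt{1+\Var X}.
\]
For $0<\beta\le\pi$ and $j\in\Z$, let
\[
h_\beta(j):=\frac1{2\pi}\int_{-\beta}^{\beta}e^{\mathrm ijt}\,dt=\frac{\sin(\beta j)}{\pi j},\qquad h_\beta(0)=\frac\beta\pi.
\]
Clearly $|h_\beta|\le\beta/\pi$. The next lemma shows that $h_\beta(X-\tau)$ is an almost unbiased estimator of $p_w$ as soon as $\beta$ is slightly larger than $1/\sigma_w$.

\begin{lemma}\label{lem:size}
Let $w$ be a positive vector and let $X$ be the size of a sample from $\mu_w$.
\begin{enumerate}
\item[(i)] $X$ is distributed as a sum of independent Bernoulli variables with means $l_a/(1+l_a)$, where $l_1,\dots,l_n$ are the eigenvalues of $B^{1/2}WB^{1/2}$.
\item[(ii)] If $\frac12\le w_i'/w_i\le2$ for all $i$, then $\frac12\le\sigma_{w'}^2/\sigma_w^2\le2$.
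\item[(iii)] $\min\{F_w,1-F_w\}/(7\sigma_w)\le p_w\le5/\sigma_w$.
\item[(iv)] $|\E h_\beta(X-\tau)-p_w|\le(5/\sigma_w)\exp(-2\sigma_w^2\beta^2/\pi^2)$, and the left-hand side is zero for $\beta=\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix~\ref{app:size}.
\end{proof}

This estimator takes both signs. To turn it into an acceptance probability, we need its mean to stay away from zero after a noisy copy has been observed. This is ensured by the following lemma.

\begin{lemma}\label{lem:stable}
Let $\ell\ge\ln(en)$, $\delta:=1/(32\ell)$ and $o\sim N_\delta\mu_w$. Then
\[
\Pr\bigl(|F_{w\rho^o}-F_w|\ge\tfrac18\bigr)\le2e^{-\ell}.
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:stable}.
\end{proof}

\subsection{General algorithm}

Fix an integer $\ell\ge\max\{4,\ln(en\Lambda)\}$. Put $\delta:=1/(32\ell)$, $a_0:=1/2240$ and $q:=C_0\ell^2$, where $C_0$ is a sufficiently large absolute integer constant. Algorithm~\ref{alg:sized} generates a noisy copy of a sample from $\nu_w$. Its first two lines are specified in the proof of Lemma~\ref{lem:sized}.

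\begin{algorithm}[ht]
\caption{$\sized(w)$}\label{alg:sized}
\begin{algorithmic}[1]
\REQUIRE positive vector $w$ with $|\ln w_i|\le192\ell^2$ for all $i$.
\STATE Find $\alpha>0$ with $\frac14\le F_{\alpha w}\le\frac34$, and replace $w$ by $\alpha w$.
\STATE Find $\hat\sigma>0$ with $\frac12\le\hat\sigma^2/\sigma_w^2\le2$, and set $\beta:=\min\{\pi,2\pi\sqrt\ell/\hat\sigma\}$.
\FOR{$1\le t\le\ell/a_0$}
\STATE Draw $o\sim N_\delta\mu_w$ and set $w':=w\rho^o$.
\STATE Draw independent $S_1,\dots,S_q\sim\mu_{w'}$ and set $Z:=\frac{\hat\sigma}{20q}\sum_{j=1}^qh_\beta(|S_j|-\tau)$.
\STATE With probability $\min\{1,\max\{0,Z\}\}$, stop and return $o$.
\ENDFOR
\RETURN an arbitrary sign vector
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:sized}
Suppose that exact samples from all reweightings of $\mu$ are available. Then Algorithm~\ref{alg:sized} can be implemented with $O(\ell^3)$ such samples so that its output is $O(\ell e^{-\ell})$-close to $N_\delta\nu_w$.
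\end{lemma}

\begin{proof}
\emph{Line 1.} Put
\[
\alpha_-:=\frac1{4\Tr(B)\max_iw_i},\qquad\alpha_+:=\frac{4n\Lambda}{\Tr(B)\min_iw_i}.
\]
We use Lemma~\ref{lem:size}(i). For the weights $\alpha_-w$ we have $\E X\le\frac14$, so $F_{\alpha_-w}\le\frac14$. For the weights $\alpha_+w$, the $\tau$ largest numbers $l_a$ are at least $4n$, so $1-F_{\alpha_+w}\le\tau/(4n)\le\frac14$. The derivative of $F_{\alpha w}$ in $\ln\alpha$ is $\Cov(\one\{X\ge\tau\},X)$, which is at most $n$ in absolute value.

Bisect $[\ln\alpha_-,\ln\alpha_+]$. At each midpoint, estimate $F_{\alpha w}$ to within $\frac1{16}$ from $O(\ell)$ samples, with failure probability at most $e^{-\ell}$. Stop if the estimate lies in $[\frac38,\frac58]$. Otherwise move the left endpoint to the midpoint if the estimate is below $\frac38$, and the right endpoint if it is above $\frac58$. If all estimates are accurate, the interval always contains a point where $F_{\alpha w}=\frac12$. The search then stops with a valid $\alpha$, at the latest when the interval has length at most $1/(16n)$. The initial length is $O(\ell^2)$, so this takes $O(\ell)$ steps. We cut the search off after that many steps in any case.

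\emph{Line 2.} For two independent sizes $X,X'$, the variable $Y:=1+(X-X')^2/2$ has mean $\sigma_w^2$. Put $V:=\Var X$. The difference $X-X'$ is a sum of independent symmetric variables with values in $\{0,\pm1\}$. Hence $\E(X-X')^4\le2V+12V^2$ and $\Var Y\le V/2+2V^2\le2\sigma_w^4$. By Chebyshev's inequality, the mean of $32$ copies of $Y$ is within $\sigma_w^2/2$ of $\sigma_w^2$ with probability at least $\frac34$. Let $\hat\sigma^2$ be the median of $O(\ell)$ such means. It is valid with probability at least $1-e^{-\ell}$.

From now on, assume that lines 1 and 2 have succeeded. This excludes an event of probability $O(\ell e^{-\ell})$.

\emph{The ideal loop.} Since $\rho\le2$, Lemma~\ref{lem:size}(ii) shows that both $\sigma_w$ and $\sigma_{w'}$ lie in $[\hat\sigma/2,2\hat\sigma]$ for every $o$. Define
\[
a(o):=\hat\sigma p_{w'}/20.
\]
By \eqref{eq:bayes}, $p_{w'}=\Pr(|S|=\tau\mid o)$, where $S\sim\mu_w$ is the set of which $o$ is a noisy copy. By Lemma~\ref{lem:size}(iii), $a(o)\le\frac12$ for all $o$, and $\E a(o)=\hat\sigma p_w/20\ge a_0$. Suppose that each proposal were accepted with probability exactly $a(o)$. Then the accepted vector would have the law of $o$ given $|S|=\tau$, which is $N_\delta\nu_w$. All proposals would be rejected with probability at most $(1-a_0)^{\ell/a_0}\le e^{-\ell}$.

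\emph{The actual loop.} Call $o$ good if $\frac18\le F_{w'}\le\frac78$. By Lemma~\ref{lem:stable}, a proposal is good with probability at least $1-2e^{-\ell}$. Condition on a good $o$. By Lemma~\ref{lem:size}(iii) and (iv),
\[
a_0\le a(o)\le\tfrac12,\qquad|\E Z-a(o)|\le\tfrac12e^{-2\ell}\le\tfrac12a_0.
\]
The variable $Z$ is the mean of $q$ independent terms of absolute value at most $\hat\sigma\beta/(20\pi)\le\sqrt\ell/10$. For $C_0$ large enough, Hoeffding's inequality gives $|Z-\E Z|\le a_0/2$ with probability at least $1-e^{-2\ell}$. On this event $0\le Z\le1$. On its complement, the truncation in line 6 changes $Z$ by at most $\sqrt\ell/10$. So the probability of accepting $o$ differs from $a(o)$ by at most
\[
\bigl(\tfrac12+\tfrac{\sqrt\ell}{10}\bigr)e^{-2\ell}\le e^{-\ell}.
\]
Thus one pass of the actual loop can be coupled with one pass of the ideal loop so that they differ with probability at most $3e^{-\ell}$. There are $O(\ell)$ passes, and each uses $q+1$ samples. The claim follows.
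\end{proof}

We can now prove the general reduction.

\begin{theorem}[Complexity of volume sampling]\label{thm:vol}
Let $B$ be an $n\times n$ real symmetric positive semidefinite matrix, let $1\le\tau\le\Rank(B)$, let $\Lambda\ge\Tr(B)/\lambda_\tau$, and let $0<\eps\le\frac12$. A set that is $\eps$-close to $\Vol_\tau(B)$ can be generated with
\[
O\bigl(\ln^8(n\Lambda/\eps)\bigr)
\]
solves of accuracy $(\eps/(n\Lambda))^{O(1)}$ and $O(n)$ additional operations per solve. Each solve is with a matrix $B+D$, where $D$ is positive diagonal and $|\ln(D_{ii}/\Tr(B))|=O(\ln^2(n\Lambda/\eps))$.
\end{theorem}

\begin{proof}
Take $\ell:=\lceil C\ln(n\Lambda/\eps)\rceil$ for a large absolute constant $C$, and $T:=2\ell/\delta^2=2048\ell^3$. Run Algorithm~\ref{alg:denoise} from $w=(1,\dots,1)$ with $\mathcal O:=\sized$. Since $\ln\rho\le3\delta$, every argument of $\mathcal O$ satisfies $|\ln w_i|\le3\delta T=192\ell^2$.

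With exact samples from the reweightings of $\mu$, Lemmas~\ref{lem:denoise} and~\ref{lem:sized} bound the error by $O(\ell^4e^{-\ell})+ne^{-\ell}$. There are $O(\ell^6)$ such samples in total. Generate each by Theorem~\ref{thm:dpp} with error $e^{-\ell}$, using $O(\ell^2)$ solves of accuracy $e^{-O(\ell)}$. The total error is then $O((n+\ell^6)e^{-\ell})$, which is at most $\eps$ for large $C$.

The weights in any solve are products of three factors: the outer weights (possibly updated by one proposal), a scalar in $[\alpha_-,\alpha_+]$, and a factor $e^{\pm O(\ell)}$ from Theorem~\ref{thm:dpp}. Since $D=W^{-1}$, the bound on $D$ follows.
\end{proof}

\section{Examples of applications}\label{sec:examples}

Any solver for $B+D$ or $A^TWA$ now gives a sampler. The solver may be randomized and succeed only with probability $\frac12$. In that case we run it a logarithmic number of times and keep the vector $z$ with the least value of $\frac12\langle Mz,z\rangle-\langle b,z\rangle$, which is the vector with the least error in $\|\cdot\|_M$. A union bound over the solves then adds at most $\eps$ to the error of the sampler.

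\subsection{Sparse matrices}

Suppose that a bound $0<\ulam\le\lambda_n$ is known, and put $P:=(\ulam I+D)^{-1/2}$. A $\gamma$-solve with $B+D$ is equivalent to a $\gamma$-solve with
\[
M':=P(B+D)P=I+P(B-\ulam I)P.
\]
Since $\|P\|^2\le1/\ulam$, the Courant--Fischer theorem gives
\begin{equation}\label{eq:shift}
1\le\lambda_i(M')\le\lambda_i/\ulam,\qquad1\le i\le n.
\end{equation}
So, after scaling, the shifted systems satisfy the same spectral bounds as $B$.

\begin{corollary}
Let $N:=\nnz(B)+n$. Under the assumptions of Theorem~\ref{thm:vol}, a set that is $\eps$-close to $\Vol_\tau(B)$ can be generated in $\tO(nN)$ operations. If $\ulam I\preceq B\preceq\kappa\ulam I$ for known $\ulam,\kappa>0$, then $\tO(N\sqrt\kappa)$ operations suffice.
\end{corollary}

\begin{proof}
Use the conjugate gradient method, whose steps cost $O(N)$. In exact arithmetic it solves a system with $B+D$ in at most $n$ steps. Under the second assumption, \eqref{eq:shift} shows that it performs a $\gamma$-solve with $M'$ in $O(\sqrt\kappa\ln(2/\gamma))$ steps, and we may take $\Lambda=n\kappa$.
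\end{proof}

For $N=O(n)$, the first bound is the quadratic cost asked for in \cite{rk}, up to logarithmic factors. For bounded $\kappa$, the second bound is nearly linear in the size of the input.

\subsection{Dense matrices}

For a positive definite $n\times n$ matrix $M$ and $0\le k<n$, put
\[
\bar\kappa_{k,p}(M):=\Bigl(\frac1{n-k}\sum_{i>k}\Bigl(\frac{\lambda_i(M)}{\lambda_n(M)}\Bigr)^p\Bigr)^{1/p}.
\]
Derezi\'nski and Sidford \cite{ds} proved the following. For any fixed $p>\frac14$, if $1/\gamma$ and the condition number of $M$ are polynomial in $n$, then a $\gamma$-solve with $M$ can be performed with high probability in $\tO(n^2\bar\kappa_{k,p}(M)^{1/2}+k^\omega)$ operations.

\begin{corollary}
Fix $p>\frac14$. Let $B$ be positive definite, let $\lambda_n$ be known up to a constant factor, and let $\lambda_1/\lambda_n$ and $1/\eps$ be bounded by a known polynomial in $n$. Given $k$ and $\bar\kappa\ge\bar\kappa_{k,p}(B)$, for every $1\le\tau\le n$ a set that is $\eps$-close to $\Vol_\tau(B)$ can be generated in $\tO(n^2\sqrt{\bar\kappa}+k^\omega)$ operations.
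\end{corollary}

\begin{proof}
By \eqref{eq:shift}, $M'$ has polynomial condition number and $\bar\kappa_{k,p}(M')=O(\bar\kappa)$. Apply Theorem~\ref{thm:vol} with $\Lambda=\Tr(B)/\ulam$.
\end{proof}

For example, let $\lambda_i=\Theta(i^{-\beta})$ with $0\le\beta<4$. Choose $k=0$ and $p>\frac14$ with $p\beta<1$. Then $\bar\kappa=O(1)$, and a sample costs $\tO(n^2)$ operations. If $B$ is well-conditioned apart from $k$ large eigenvalues, a sample costs $\tO(n^2+k^\omega)$ operations, even when $\tau$ is much larger than $k$.

\subsection{Diagonally dominant matrices and spanning trees}

A symmetric matrix $M$ is diagonally dominant if $M_{ii}\ge\sum_{j\ne i}|M_{ij}|$ for all $i$. For a positive definite matrix of this kind, the solver of Peng and Spielman \cite{ps} performs a $\gamma$-solve with probability at least $\frac12$. Its depth is polylogarithmic in the dimension, the condition number and $1/\gamma$, and its work is $\nnz(M)$ times such a polylogarithm.

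\begin{corollary}
Under the assumptions of Theorem~\ref{thm:vol}, if $B$ is diagonally dominant, then a set that is $\eps$-close to $\Vol_\tau(B)$ can be generated with work $\tO(\nnz(B)+n)$ and depth $\tO(1)$.
\end{corollary}

\begin{proof}
Each matrix $B+D$ is diagonally dominant, and the logarithm of its condition number is $O(\ln^2(n\Lambda/\eps))$. All other vector operations of the sampler are coordinatewise, or are sums, maxima and minima.
\end{proof}

\begin{corollary}[Random spanning trees]\label{cor:trees}
Consider a connected graph with $n$ edges and edge weights $c_e\in[1,U]$. Let $\mu$ be the distribution on its spanning trees with $\mu(S)\propto\prod_{e\in S}c_e$. A set of edges that is $\eps$-close to $\mu$ can be generated with $O(\ln^2(n/\eps))$ Laplacian solves on reweightings of the graph. In particular, it can be generated with work $\tO(n)$ and depth $\tO(1)$.
\end{corollary}

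\begin{proof}
Take the signed edge-vertex incidence matrix, multiply row $e$ by $\sqrt{c_e}$, and delete one column. Call the result $A\in\R^{n\times d}$. For $|S|=d$, the minor $\Det((AA^T)_{S\times S})$ equals $\prod_{e\in S}c_e$ if $S$ is a spanning tree, and zero otherwise. Hence $\mu=\Vol_d(AA^T)$. The matrix $A^TWA$ is a weighted Laplacian with one row and column deleted. It is diagonally dominant, and for the weights in Theorem~\ref{thm:dpp} its condition number is polynomial in $nU/\eps$. Products with $A$ and $A^T$ take linear work and logarithmic depth.
\end{proof}

\subsection{Coordinate descent}

Suppose that the method of \cite{rk} is run on a function $f$ for $k$ iterations, with blocks that are $(\eps/k)$-close to $\Vol_\tau(B)$. A step is skipped if its submatrix is singular. The iterates can then be coupled with those of the exact method so that they all agree with probability at least $1-\eps$. No step increases $f$. Hence the bounds of \cite{rk} on $\E f(x_k)-\min f$ remain valid after adding $\eps(f(x_0)-\min f)$.

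\section{Conclusion}

We have shown that a determinantal sample is the pattern of slopes at the solution of a random piecewise linear equation. This reduces volume sampling of any size to polylogarithmically many linear solves. The reduction gives no gain for matrices whose shifted systems can only be solved by dense elimination, and we have not tested it numerically. Several questions remain open.
\begin{itemize}
\item \textbf{Prescribed size.} Theorem~\ref{thm:dpp} has small explicit constants, while Theorem~\ref{thm:vol} has large constants and eight logarithms. Is there an analogue of \eqref{eq:intro} for $\Vol_\tau(B)$ itself?
\item \textbf{Exact sampling.} Theorem~\ref{thm:rep} is exact, but our algorithms have error $\eps$. Can an exact sample be obtained at the same expected cost, with no dependence on the spectrum?
\item \textbf{Non-symmetric kernels.} Theorem~\ref{thm:rep} also covers random arborescences and perfect matchings of planar bipartite graphs. There $R$ need not be a contraction. Can \eqref{eq:fixed} still be solved quickly?
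\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:size}}\label{app:size}

\begin{proof}
(i) The matrix $L:=W^{1/2}BW^{1/2}$ has the same eigenvalues as $B^{1/2}WB^{1/2}$, and
\[
\E z^X=\frac{\Det(I+zL)}{\Det(I+L)}=\prod_{a=1}^n\frac{1+zl_a}{1+l_a}.
\]

(ii) We have $\frac12B^{1/2}WB^{1/2}\preceq B^{1/2}W'B^{1/2}\preceq2B^{1/2}WB^{1/2}$. So each ordered eigenvalue changes by a factor between $\frac12$ and $2$. By (i), $\Var X=\sum_ag(l_a)$ with $g(l):=l/(1+l)^2$. The derivative of $\ln g$ in $\ln l$ is $(1-l)/(1+l)\in[-1,1]$. Hence each term also changes by a factor between $\frac12$ and $2$.

(iv) Put $k_a:=l_a/(1+l_a)$. For $|t|\le\pi$,
\[
|1-k_a+k_ae^{\mathrm it}|^2=1-4k_a(1-k_a)\sin^2(t/2)\le\exp\bigl(-4k_a(1-k_a)t^2/\pi^2\bigr).
\]
Multiplying these bounds and using $\Var X=\sigma_w^2-1$, we get $|\E e^{\mathrm itX}|\le e^2\exp(-2\sigma_w^2t^2/\pi^2)$. Since $h_\pi(j)=\one\{j=0\}$, we have $p_w=\E h_\pi(X-\tau)$. Therefore, for $0\le\beta\le\pi$ and with $h_0:=0$,
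\[
|\E h_\beta(X-\tau)-p_w|\le\frac{e^2}{\pi}\int_\beta^\infty e^{-2\sigma_w^2t^2/\pi^2}\,dt\le\frac{e^2\sqrt{\pi/8}}{\sigma_w}\,e^{-2\sigma_w^2\beta^2/\pi^2}.
\]
The last step uses $t^2\ge\beta^2+(t-\beta)^2$. It remains to note that $e^2\sqrt{\pi/8}<5$.

(iii) The upper bound is the case $\beta=0$ of the last display. For the lower bound, put $f(j):=\Pr(X=j)$ and let $j^*$ maximize $f$. By Chebyshev's inequality, $|X-\E X|<2\sigma_w$ with probability at least $\frac34$. This range contains at most $4\sigma_w+1\le5\sigma_w$ integers, so $f(j^*)\ge1/(7\sigma_w)$.

As a convolution of Bernoulli laws, $f$ is log-concave and is supported on an interval. If $j^*\le\tau$, this implies $f(j^*)f(\tau+j)\le f(\tau)f(j^*+j)$ for all $j\ge0$. Summing over $j$ gives $f(j^*)F_w\le p_w$. If $j^*\ge\tau$, the same argument in the other direction gives $f(j^*)\Pr(X\le\tau)\le p_w$, and $\Pr(X\le\tau)\ge1-F_w$.
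\end{proof}

\section{Proof of Lemma~\ref{lem:stable}}\label{app:stable}

\begin{proof}
Let $o$ be a $\delta$-noisy copy of $s\sim\mu_w$, and put $\chi:=\one\{|S|\ge\tau\}$. Reveal the coordinates of $o$ one at a time, in an independent uniformly random order. Let $Y_j$ be the conditional expectation of $\chi$ given the first $j$ indices and their values. This is a martingale with $Y_0=F_w$ and, by \eqref{eq:bayes}, $Y_n=F_{w\rho^o}$.

Condition on the first $j$ steps. The conditional law of $s$ is a reweighting of $\mu$. By Lemma~\ref{lem:kernel}, it satisfies \eqref{eq:signs} with a symmetric matrix $R$ such that $\|R\|\le1$. Comparing coefficients in \eqref{eq:signs} gives $\E s_i=R_{ii}$ and $\E s_is_k=R_{ii}R_{kk}-R_{ik}^2$ for $i\ne k$. Thus the covariance matrix of $s$ is $I-(R_{ik}^2)_{i,k}$. The subtracted matrix is symmetric, has non-negative elements, and has row sums at most $1$. Hence $\Cov(s)\preceq2I$.

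Put $c_i:=\Cov(\chi,s_i)$. Since $\Var\chi\le\frac14$, the Cauchy--Schwarz inequality gives $|c_i|\le\frac12$ and
\[
\|c\|^2=\Cov\bigl(\chi,\langle c,s\rangle\bigr)\le\tfrac12\cdot\sqrt2\,\|c\|.
\]
So $\|c\|^2\le\frac12$. If the next revealed index is $i$, then by Bayes' rule
\[
Y_{j+1}-Y_j=\frac{\E[\chi(1+\delta o_is_i)]}{1+\delta o_i\E s_i}-\E\chi=\frac{\delta o_ic_i}{1+\delta o_i\E s_i},
\]
where the expectations are over $s$ with $o_i$ held fixed. The absolute value of this increment is at most $2\delta|c_i|\le\delta$. The index $i$ is uniform among $n-j$ candidates, so the conditional variance of the increment is at most $4\delta^2\|c\|^2/(n-j)\le2\delta^2/(n-j)$. These variances sum to at most $2\delta^2\ln(en)\le2\delta^2\ell$.

Freedman's inequality \cite{freedman} states that a martingale whose increments are bounded by $\delta$, and whose conditional variances sum to at most $V$, satisfies
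\[
\Pr(|Y_n-Y_0|\ge a)\le2\exp\Bigl(-\frac{a^2}{2(\delta a+V)}\Bigr).
\]
For $a=\frac18$, $\delta=1/(32\ell)$ and $V=2\delta^2\ell$, the right-hand side equals $2e^{-4\ell/3}\le2e^{-\ell}$.
\end{proof}

\end{document}
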